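# HOMOLOGICAL MIRROR SYMMETRY FOR ENRIQUES SURFACES AND K3 SURFACES WITH INVOLUTION

Claude

*Autonomous unpublished manuscript*

**Introduction.** To a family of K3 surfaces polarized by a lattice $M$, and a splitting $M^\perp=U\oplus\check M$, Dolgachev **[7]** attaches a mirror family polarized by $\check M$. If $M$ is the invariant lattice of a non-symplectic involution, then so is $\check M$. Borcea **[4]** and Voisin **[29]** used this to construct mirror pairs of Calabi–Yau threefolds. For a fixed-point-free involution one finds $\check M\cong M$, so Enriques surfaces should be their own mirrors (**[7]**, Example 9.1; see also **[10]**).

These are statements about lattices. Kontsevich's conjecture **[17]** asks for much more. For a K3 surface $X$ with a Kähler form, and its mirror $Y$, one expects the following.

- **HMS1.** The derived Fukaya category $D\mathcal F(X)$ is equivalent to $D^b(Y)$.
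- **HMS2.** The splitting singles out the equivalence: the line bundles on $Y$ are the Lagrangian spheres, in prescribed classes, which are special near the corresponding cusp of the moduli space.
- **HMS3.** Automorphisms of $X$ compatible with the splitting become automorphisms of $Y$, so that the equivalence descends to quotients.

Property HMS1 was proved by Seidel **[26]** for the quartic, by Sheridan and Smith for some further families (see **[27]**), and by Hacking and Keating **[13]** for every rational Kähler class. We prove HMS2 and HMS3 for every rational Kähler class (Theorems (6.1) and (6.3)). The main consequence is homological mirror symmetry for Enriques surfaces (Theorem (7.1)):

> *The derived Fukaya category of any Enriques surface, with any Kähler form of rational class, is the derived category of coherent sheaves on an Enriques surface over the Novikov field.*

More generally, every non-symplectic involution which has a lattice mirror acts on the Fukaya category as that mirror involution. This gives a categorical form of the Borcea–Voisin duality. Its counterpart for torus fibrations is due to Gross and Wilson **[12]**. To my knowledge the categorical statements are new.

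From **[13]** we use only the existence of an equivalence. It turns an involution of $X$ into some autoequivalence of a K3 surface of Picard number 19, and the problem is to show that this autoequivalence is geometric. One could look for a fixed point on the space of stability conditions, but that requires global information on this space in high Picard rank. For recent work on that space see **[9,24]**; we do not use it.

Our method is as follows. Special Lagrangian spheres are unique in their classes, so every symmetry permutes them. In Sections 2 and 3 we compare their phases, using the degree estimate of Thomas and Yau **[28]**. We find that they satisfy Kodaira vanishing and that their Floer groups form a finitely generated ring. The idea of recovering the mirror from such a ring goes back to Seidel (see **[30]**). Sections 4 and 5 show that these properties, together with a chain of tori, characterize the powers of an ample line bundle. We deform to Picard number one, where the work of Bayer and Bridgeland **[2]** applies, and return to the special fibre by a residue argument. Sections 6 to 8 contain the applications.

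We do not treat irrational Kähler classes. For threefolds, our symplectic side is a category built from the two factors, not the Fukaya category of a resolution.

## 1. Fukaya categories and periods.

Let $\Lambda$ be the universal Novikov field over $\mathbf C$. It is abstractly isomorphic to $\mathbf C$, so results on complex varieties apply to varieties over $\Lambda$. A *root* is a lattice vector of square $-2$. We write $\hom^*(A,B)=\sum_i\dim\operatorname{Hom}^i(A,B)$. The twist in a spherical object $A$ is
$$\mathsf T_AB=\operatorname{Cone}(\operatorname{Hom}^*(A,B)\otimes A\to B).$$

Let $X$ be a K3 surface with a holomorphic 2-form $\Omega$ and a Kähler form $\omega$ of rational class $\kappa$. A *grading* of a Lagrangian surface $A$ is a function $\alpha_A:A\to\mathbf R$ such that $e^{-i\pi\alpha_A}\Omega|_A$ is real. This real form orients $A$. The shift $[1]$ adds $1$ to $\alpha_A$. If $\alpha_A$ is constant, $A$ is *special*, of *phase* $\alpha_A$.

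A *brane* is a closed graded Lagrangian with a spin structure, a unitary local system of rank one, and an almost complex structure for which it bounds no non-constant disc and meets no non-constant sphere. The last condition is generic. Let $D\mathcal F(X)$ be the split-closed derived category of branes. We use the following standard facts (**[26]**, §§8–9; **[22]**; **[27]**; our conventions for degrees are those of **[16]**).

- **(F1)** There is a natural isomorphism $\operatorname{Hom}^*(A,A)\cong H^*(A,\Lambda)$, and $\chi(A,B)=-[A]\cdot[B]$. If $A$ and $B$ are transverse, $\operatorname{Hom}^*(A,B)$ is the cohomology of a complex with basis $A\cap B$. The degree of $p\in A\cap B$ is $\alpha_A(p)-\alpha_B(p)+\theta$, with $0<\theta<2$.
- **(F2)** Graded symplectomorphisms act by autoequivalences. Isotopic graded spheres are isomorphic objects, whatever the auxiliary choices.
- **(F3)** The Dehn twist in a Lagrangian sphere $V$, with its standard grading, sends a sphere $A$ to $\mathsf T_VA$.

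**Theorem (1.1)** (Hacking–Keating **[13]**). *There is a projective K3 surface $Y$ over $\Lambda$, of Picard number $19$, and an $A_\infty$-equivalence $D\mathcal F(X)\cong D^b(Y)$.*

The result is stated in **[13]** for integral $\kappa$ and over $\mathbf C((q))$. We have rescaled $\omega$ and extended scalars. The precise class of branes allowed does not matter, by automatic generation **[11]**.

Let $N=\kappa^\perp\subset H^2(X,\mathbf Z)$, and fix any splitting $N=U\oplus P$. Then
$$P\cong U\oplus E_8^2\oplus\langle-2n\rangle$$
is the lattice $M_n$ of **[7]**, §7. Write the vectors of $N$ as $v=(r,c,s)$, with $c\in P$ and $v^2=c^2-2rs$. Put
$$f=(0,0,1),\qquad \delta_D=(1,D,\tfrac12D^2+1)\quad(D\in P).$$

We use the tube domain realization of **[7]**, §4. For $z=B+i\eta\in P_{\mathbf C}$ with $\eta^2>0$, put
$$\Omega_z=(1,z,\tfrac12z^2),\qquad Z_z(v)=\Omega_z\cdot v=c\cdot z-s-\tfrac12rz^2 .$$
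We let $\eta$ range over that half of the positive cone for which this domain contains the period of $X$. Let $\mathcal T$ be the set of $z$ such that $Z_z$ vanishes on no root.

By the Torelli theorem, $\mathcal T$ carries a family of marked K3 surfaces $X_z$, with holomorphic forms $\Omega_z$ and Ricci-flat Kähler forms of class $\kappa$. By Moser's theorem, a path in $\mathcal T$ identifies its end fibres as graded symplectic manifolds. Up to isotopy, the identification depends only on the homotopy class of the path (see **[27]**, §3).

Put $c_B=c-rB$. A direct computation gives
$$\operatorname{Im}Z_z(v)=\eta\cdot c_B,\qquad 2r\operatorname{Re}Z_z(v)=r^2\eta^2+v^2-c_B^2. \tag{1}$$
If $\operatorname{Im}Z_z(v)=0$, then $c_B^2\le0$.

Fix an open chamber $\mathcal C$ cut out of the positive cone by the roots of $P$, and set
$$\mathcal U=\{B+i\eta:\ \eta\in\mathcal C,\ \eta^2>2\}.$$
By (1), $\mathcal U\subset\mathcal T$. Since $\mathcal U$ is convex, one choice of a path from the period of $X$ to $\mathcal U$ identifies all the $X_z$, $z\in\mathcal U$, with $(X,\omega)$.

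## 2. Special Lagrangian cycles near the cusp.

**Definition.** A non-zero vector $v\in N$ with $v^2\ge-2$ is *indecomposable* at $z\in\mathcal T$ if it is not a sum of two or more vectors $v_j\in N$ with $v_j^2\ge-2$ and $Z_z(v_j)\in\mathbf R_{>0}Z_z(v)$.

**Lemma (2.1).** *(i) A root which is indecomposable at $z$ is the class of a unique special Lagrangian sphere in $X_z$. This sphere persists under small changes of $z$. Along a path on which the root stays indecomposable, these spheres form an isotopy.*

*(ii) If $f$ is indecomposable at $z$, then $X_z$ has a fibration whose smooth fibres are special Lagrangian tori of class $f$. Each smooth fibre persists under small changes of $z$.*

*Proof.* Let $v$ be the class in question, and write $Z_z(v)\in\mathbf R_{>0}e^{i\pi\theta}$. Hyperkähler rotation gives a K3 surface whose smooth curves are the special Lagrangians of phase $\theta$. Its Picard lattice is $\{w\in N:Z_z(w)\in\mathbf Re^{i\pi\theta}\}$, and the Kähler degree of $w$ is $e^{-i\pi\theta}Z_z(w)$.

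By Riemann–Roch, $v$ is effective. Irreducible curves have square at least $-2$, so every divisor of class $v$ is reduced and irreducible. If $v^2=-2$, there is only one such divisor, and it is a smooth rational curve. If $v=f$, the divisors form an elliptic pencil.

A special Lagrangian sphere persists by **[19]**, and uniqueness then gives the isotopy. A smooth fibre persists because the line bundle of class $f$ deforms with the rotated surface and has $H^1=0$. ∎

**Lemma (2.2)** (cf. **[28]**). *Let $A$ and $B$ be special Lagrangian spheres in the same $X_z$, of phases $\alpha$ and $\beta$. If $\operatorname{Hom}^i(A,B)\ne0$, then $0\le i+\beta-\alpha\le2$.*

*Proof.* Apply (F1) to arbitrarily small transverse perturbations of $B$. ∎

The next lemma is the numerical side of the stability of points and line bundles (cf. **[5]**).

**Lemma (2.3).** *The class $f$ is indecomposable everywhere on $\mathcal U$. The class $\delta_D$ is indecomposable at every point of $\mathcal U$ of the form $D+uA$, with $A\in\mathcal C$ and $u\in\mathbf C$.*

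*Proof.* We have $Z_z(f)=-1$. Suppose $f=\sum v_j$ with $v_j^2\ge-2$ and $Z_z(v_j)<0$. By (1) all $r_j\le0$, so all $r_j=0$. Then $c_j\perp\eta$ and $c_j^2\ge-2$, so $c_j=0$ because $\eta\in\mathcal C$. Thus each $v_j$ is a positive multiple of $f$, and there is only one summand.

For the second assertion we may translate by $D$ and assume $D=0$. Write $A^2=2d$ and $u=b+iw$, so that $dw^2>1$. Consider the quadratic form
$$Q(v)=\frac{(A\cdot c)^2}{2d}-2rs+2r^2 .$$
If $v^2\ge-2$, then $Q(v)\ge0$. This is clear for $r=0$, and otherwise follows from $Q(v)\ge v^2+2r^2$.

Both $Q$ and $Z_z$ factor through $\bar v=(r,A\cdot c,s)\in\mathbf R^3$, where $Q$ has signature $(2,1)$. On the kernel of $Z_z$ in $\mathbf R^3$ it equals $2r^2(1-dw^2)$, so it is negative there. Hence the conditions $Q\ge0$ and $Z_z\in\mathbf R_{>0}Z_z(\delta_0)$ define a convex plane cone bounded by two isotropic rays.

One of these rays contains $\bar\delta_0$. So in a decomposition of $\delta_0$ every $\bar v_j$ is a positive multiple of $\bar\delta_0$. Then all $r_j\ge1$, while $\sum r_j=1$. ∎

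For $D\in P$, let $L_D\in D\mathcal F(X)$ be the special Lagrangian sphere of class $\delta_D$ and phase $0$ at a point $D+i\eta\in\mathcal U$. By Lemmas (2.1) and (2.3), this object does not depend on $\eta$.

Fix $A\in\mathcal C$ with $A^2=2d$, and put $u_0=i/\sqrt d$. The sphere $L_D$ remains special on the half-plane $z=D+uA$, $\operatorname{Im}u>1/\sqrt d$. There $Z_z(\delta_D)=-1-du^2$, so its phase is
$$\alpha(u)=\tfrac1\pi\big(\arg(u-u_0)+\arg(u+u_0)\big)-1\in(-1,1). \tag{2}$$

**Proposition (2.4).** *If $A\in\mathcal C\cap P$, then $\operatorname{Hom}^i(L_D,L_{D+A})=0$ for $i\ne0$.*

*Proof.* On the half-plane above, both spheres are special, with phase difference $\alpha(u-1)-\alpha(u)$. This difference tends to $0$ as $\operatorname{Im}u\to\infty$. So Lemma (2.2) excludes $i<0$.

Now take $u=\frac12+iw$ with $dw^2$ slightly larger than $1$. The real and imaginary parts of $-1-du^2$ are both negative, so $\alpha(u)<-\frac12$. By symmetry $\alpha(u-1)=-\alpha(u)$. The difference exceeds $1$, which excludes $i>0$. ∎

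For $H\in P$, let $e^H$ be the isometry
$$(r,c,s)\mapsto(r,\ c+rH,\ s+c\cdot H+\tfrac12rH^2)$$
of $N$. It extends to $H^2(X,\mathbf Z)$, fixing $\kappa$ (**[7]**, Proposition 6.2), and it sends $\Omega_z$ to $\Omega_{z+H}$.

**Proposition (2.5).** *Let $H\in\mathcal C\cap2P$. There is a graded symplectomorphism $\phi$ which acts on $N$ as $e^H$, satisfies $\phi(L_D)\cong L_{D+H}$, and is the square of another graded symplectomorphism.*

*Moreover, there are torus branes $T_0,\dots,T_m$ of class $f$ such that $T_m=\phi(T_0)$, consecutive $T_j$ are disjoint, and $\hom^*(L_0,T_0)=1$.*

*Proof.* By the Torelli theorem, $e^{H/2}$ is induced by isomorphisms $X_z\to X_{z+H/2}$ which preserve the metrics and the holomorphic forms. So the family over the line $z=(b+i)H$, $b\in\mathbf R$, descends to the circle $\mathbf R/\frac12\mathbf Z$. Trivialize it over the line by a symplectic connection pulled back from the circle, and let $\phi$ be the square of the monodromy. It carries special Lagrangians at $z$ to those at $z+H$. This proves the first assertion.

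Consider the smooth fibres of class $f$, for all $b\in\mathbf R$, and the equivalence relation generated by disjointness. Distinct fibres for the same $b$ are disjoint. If $T$ and $T'$ are two such fibres, the small deformations of $T'$ for nearby $b$ are still disjoint from $T$. So there is only one equivalence class.

Let $T_0$ be a fibre for $b=0$, and join it by a chain to $\phi(T_0)$, which is a fibre for $b=1$. For $b=0$, the sphere $L_0[1]$ is a curve in the same rotated surface as $T_0$. The two curves have intersection number $1$, so they meet transversally in one point. ∎

Let $N(Y)$ be the algebraic Mukai lattice of the surface in Theorem (1.1). It has rank $21$.

**Lemma (2.6).** *There is an isometric embedding $N\subset N(Y)$ of finite index, under which the Mukai vector of a brane is its homology class.*

*Proof.* At a very general point of $\mathcal U$, no two independent vectors of $N$ have $\mathbf R$-proportional periods. There every root is indecomposable, so every root is the class of a sphere. Roots generate $N$.

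By (F1), the subgroup of $N(Y)$ generated by spheres is isometric to $N$ modulo its radical. Since $N$ also has rank $21$, the radical is zero. The Mukai vector of any other brane is determined by its pairings with spheres. ∎

## 3. The syzygy sphere.

Fix $H\in\mathcal C\cap2P$, with $H^2=2d$, and write $L_k=L_{kH}$. Note that $d\ge4$.

**Proposition (3.1).** *For $k\gg0$, the composition map*
$$\operatorname{Hom}(L_0,L_1)\otimes\operatorname{Hom}(L_{-k},L_0)\to\operatorname{Hom}(L_{-k},L_1)$$
*is surjective.*

*Proof.* The cokernel embeds in $\operatorname{Hom}(L_{-k},E)$, where $E=\mathsf T_{L_0}L_1$. We work in the half-plane $z=uH$, $u=b+iw$.

We shall find a point $u_3$ with $u_3H\in\mathcal U$ at which $E$ is a special Lagrangian sphere of phase greater than $1$. This suffices. By (2), the phase $\alpha(u_3+k)$ of $L_{-k}$ tends to $-1$ as $k\to\infty$. So the difference of phases eventually exceeds $2$, and Lemma (2.2) gives $\operatorname{Hom}(L_{-k},E)=0$.

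*Step 1: the roots which vanish nearby.* Put $\mu=-1/(d+1)$ and
$$\Sigma=\{\mu\le b\le0,\ w>1/(2\sqrt d)\}.$$
Suppose that a root $(r,c,s)$ has period zero at a point of $\Sigma$. Then $r\ne0$, since $H\in\mathcal C$. By (1), $r^2\eta^2\le2$, while $\eta^2>\frac12$. So we may assume $r=1$.

Then $H\cdot c=2db$ is an even integer in $(-2,0]$, so $b=0$. Finally $\eta^2=2+c^2$, which forces $c=0$ and $\eta^2=2$.

Thus $u_0=i/\sqrt d$ is the only point of $\Sigma$ outside $\mathcal T$, and the only roots vanishing there are $\pm\delta_0$. The set $\Sigma\setminus\{u_0\}$ is simply connected, because $u_0$ lies on the edge of $\Sigma$. We use paths in this set to identify the corresponding fibres with $X$.

*Step 2: the twist.* The reflection in $\delta_0$ is $(r,c,s)\mapsto(-s,c,-r)$. It sends $\Omega_{uH}$ to $-du^2\,\Omega_{u'H}$, where $u'=-1/(du)$ is the Fricke involution of **[7]**, §7.

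Take $u$ on the imaginary axis, just above $u_0$. Then $-du^2>0$, so the Torelli isomorphism $X_{uH}\to X_{u'H}$ preserves phases. Compose it with transport back along a small half-circle to the left of $u_0$. We obtain a graded symplectomorphism $\psi$.

This is the monodromy of a family of polarized K3 surfaces acquiring one node. By the Picard–Lefschetz theorem it is the graded Dehn twist in a sphere $V$, or its inverse. So it acts on spheres as $\mathsf T_V^{\pm1}$.

Near $u_0$, the root $\delta_0$ is indecomposable. Indeed its period is small, while the periods of all vectors other than $0,\pm\delta_0$ with $v^2\ge-2$ are bounded below. By (2), the phase of $L_0$ rises from $0$ to $1$ along the half-circle from $u$ to $u'$. Hence $\psi(L_0)\cong L_0[-1]$.

Since $\operatorname{Hom}^{\pm1}(L_0,L_0)=0$, the natural morphism between $L_0$ and $\mathsf T_V^{\pm1}L_0$ is zero. So $L_0$ is a summand of a sum of shifts of $V$, and therefore it is a shift of $V$. As $\mathsf T_VV=V[-1]$, the exponent is $+1$. We conclude that $E\cong\psi(L_1)$.

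Thus $E$ is a special Lagrangian sphere at $u'$. Its phase is $\alpha(u-1)\in(0,1)$, and its class is $e=(-d-1,H,-1)$.

*Step 3: moving $E$ back to $\mathcal U$.* The Fricke involution maps the half-plane $w>1/\sqrt d$ onto the open disc $\mathfrak D$ with diameter $[0,u_0]$. By Lemma (2.3), $e$ is indecomposable on $\mathfrak D$.

Since $d+1>2\sqrt d$, the line $b=\mu$ meets $\mathfrak D\cap\Sigma$ in some point $u_1$. Move along the segment from $u'$ to $u_1$. We have
$$\operatorname{Im}Z_{uH}(e)=2dw\big(1+(d+1)b\big),$$
so the phase stays in $(0,1)$ until we reach $u_1$. There the period of $e$ is real, and negative by (1). So the phase at $u_1$ is $1$.

Now move vertically from $u_1$ to $u_2=\mu+i$. Along this segment the sublattice of vectors with real period does not change. By Step 1, no non-zero vector with $v^2\ge-2$ has period zero, so the signs of these real periods do not change either. Hence $e$ stays indecomposable, and $E$ is special of phase $1$ at $u_2$.

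Finally let $u_3$ lie slightly to the left of $u_2$. The sphere persists, and the imaginary part of its period becomes negative. So its phase exceeds $1$. ∎

## 4. K3 surfaces of Picard number one.

In this section and the next, $Y$ is any complex projective K3 surface. An object $T$ is *semirigid* if $\operatorname{Hom}^i(T,T)$ has dimension $1,2,1$ for $i=0,1,2$, and vanishes otherwise.

Let $\phi$ be an autoequivalence of $D^b(Y)$, let $L$ be a spherical object, and put $L_k=\phi^kL$. We consider the following conditions.

- **(P0)** $v(L)=(1,0,1)$, and $\phi$ acts on $H^*(Y,\mathbf Z)$ as tensoring by a line bundle $H$, where $H$ or $-H$ is ample.
- **(P1)** $\operatorname{Hom}^i(L,L_k)=0$ for $k>0$ and $i\ne0$.
- **(P2)** There are semirigid objects $T_0,\dots,T_m$ with Mukai vector $(0,0,1)$ such that $T_m=\phi T_0$, $\ \hom^*(T_j,T_{j+1})=0$ and $\hom^*(L,T_0)=1$.
- **(P3)** The composition map of Proposition (3.1) is surjective for $k\gg0$.

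Let $\operatorname{Aut}^0$ be the group of autoequivalences acting trivially on cohomology. We need two facts from **[2]**. The first is in §6 there and is restated in **[31]**; the second is in the Appendix.

- **(BB1)** If $Y$ has Picard number one, $\operatorname{Aut}^0$ acts transitively on the spherical objects with a given Mukai vector.
- **(BB2)** Elements of $\operatorname{Aut}^0$ preserve the Serre duality pairings defined by a holomorphic 2-form.

We also use Mukai's lemma, in the following form. Fix the heart of a bounded t-structure, and let $M_A$ be the direct sum of the cohomology objects of $A$. The groups $\operatorname{Ext}^p(M_A,M_B)$ vanish unless $0\le p\le2$. So the spectral sequence for $\operatorname{Hom}^*(A,B)$ has a single differential
$$\partial:\operatorname{Hom}(M_A,M_B)\to\operatorname{Ext}^2(M_A,M_B),$$
and
$$\hom^*(A,B)=\operatorname{ext}^1(M_A,M_B)+\dim\ker\partial+\dim\operatorname{coker}\partial. \tag{3}$$
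The kernel of $\partial$ consists of the maps induced by morphisms. For $A=B$ it contains the identity and has the same dimension as the cokernel. Hence
$$\operatorname{ext}^1(M_T,M_T)\le2\quad\text{for semirigid }T. \tag{4}$$

For the rest of this section, $\operatorname{Pic}Y=\mathbf Zh$.

**Lemma (4.1).** *A semirigid object $T$ with $\hom^*(\mathcal O,T)=1$ has the form $\mathsf T_{\mathcal O}^a(\mathcal O_y)[b]$.*

*Proof.* Use the heart obtained by tilting coherent sheaves at slope $0$. Its objects have non-negative degree. Those of degree $0$ form a Serre subcategory of finite length. Its simple objects are the $\mathcal O_y$ and the $F[1]$, where $F$ is a slope-stable bundle with $c_1=0$ (see **[5]**, §10). In particular $S=\mathcal O[1]$ is simple.

Put $M=M_T$ and $a_p=\operatorname{ext}^p(S,M)$. By (3), either $a_1=1$ and $a_0=a_2$, or $a_1=0$ and $|a_0-a_2|=1$.

The composites $M\twoheadrightarrow S^{a_2}\to S^{a_0}\hookrightarrow M$ form a space of dimension $a_0a_2$. It does not contain the identity, since $v(T)$ is not a multiple of $v(S)$. By (4), $\chi(M,M)\ge2a_0a_2$.

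Write $v(M)=(r,ch,s)$. Then $|r+s|=|a_0-a_1+a_2|$, and
$$\begin{aligned}(s-r)^2+2c^2h^2&=(r+s)^2-2\chi(M,M)\\&\le(a_0-a_1+a_2)^2-4a_0a_2\\&=1-2a_1(a_0+a_2).\end{aligned}$$
Hence $c=0$, so $M$ has finite length, and $|s-r|\le1$.

The function $s-r$ equals $0$ on $S$ and $1$ on $\mathcal O_y$. On any other simple object $F[1]$ it equals $c_2(F)$, which is at least $2$ because $\chi(F)\le0$. So $M$ has one composition factor $\mathcal O_y$, and all its other factors are $S$.

If $a_1=1$, the inequality gives $a_0=a_2=0$, and then $M=\mathcal O_y$. If $a_0>a_2$, the non-zero morphism $S[j]\to T$ is injective on cohomology. Its cone $\mathsf T_ST$ satisfies the hypotheses of the lemma and has shorter cohomology. If $a_2>a_0$, the same holds dually for $\mathsf T_S^{-1}T$. We conclude by induction on the length of $M$. ∎

**Lemma (4.2).** *Let $T$ be semirigid with Mukai vector $(0,0,1)$. If $\hom^*(\mathcal O_y,T)=0$ for some $y$, then $T$ is a shifted skyscraper sheaf.*

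*Proof.* The point $y$ is not in the support of $T$, so the cohomology sheaves of $T$ are torsion. A sheaf $F$ with one-dimensional support has $\operatorname{ext}^1(F,F)\ge2+c_1(F)^2\ge4$. A non-zero sheaf with finite support has $\operatorname{ext}^1(F,F)\ge2$. By (4), $T$ is a shift of a single sheaf with finite support, and the Mukai vector shows that its length is one. ∎

**Proposition (4.3).** *Assume (P0)–(P2) and $\operatorname{Pic}Y=\mathbf Zh$. Then $H$ is ample, and there is $\Psi\in\operatorname{Aut}^0$ with $\Psi L\cong\mathcal O$ and $\Psi\phi\Psi^{-1}\cong(-\otimes H)$.*

*Proof.* By (BB1) we may assume $L=\mathcal O$. By Lemma (4.1), $T_0=\mathsf T^a_{\mathcal O}(\mathcal O_y)[b]$, and the Mukai vector shows that $a$ and $b$ are even. After conjugating by $\mathsf T_{\mathcal O}^{-a}[-a]$, which fixes $\mathcal O$, the object $T_0$ is a shifted skyscraper.

By Lemma (4.2), so are $T_1,\dots,T_m=\phi T_0$. For $y'\neq y$, the object $\phi\mathcal O_{y'}$ is orthogonal to $\phi\mathcal O_y$, so it is a shifted skyscraper as well.

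Hence $\phi$ is the composite of a shift, a line bundle and an automorphism (**[14]**, Chapters 5 and 6). By (P0) and the Torelli theorem, $\phi\cong(-\otimes H)[2j]$ for some $j$. The space $\operatorname{Hom}^*(L,L_k)$ then lies in degree $-2jk$ if $H$ is ample, and in degree $2-2jk$ if $-H$ is ample. By (P1), $H$ is ample and $j=0$. ∎

## 5. Recognizing an ample line bundle.

**Theorem (5.1).** *Let $Y$ be a complex projective K3 surface of any Picard number, and let $(\phi,L)$ satisfy (P0)–(P3). Then $H$ is ample, and there is an autoequivalence of $D^b(Y)$ which sends $\mathcal O(kH)$ to $L_k$ for all $k\in\mathbf Z$.*

*Proof. Step 1: deformation.* Let $\mathfrak o=\mathbf C[[t]]$, with fraction field $K$. Let $\mathcal Y/\mathfrak o$ be a general deformation of $(Y,H)$. Its geometric generic fibre has Picard number one.

Consider simple objects without negative self-extensions, whose Mukai vector stays algebraic. Their relative moduli space is smooth over $\mathfrak o$ (**[25]**, Theorem 1.4). So $L,T_0,\dots,T_{m-1}$ extend to $\mathcal Y$. Call the extension of the first one $\mathcal L$.

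The functor $\phi$ extends too, by the argument of **[18]**, §6, which we recall. It suffices to extend $g=\phi(-)\otimes H^{-1}$, which lies in $\operatorname{Aut}^0$. The objects $g\mathcal O_y$ embed $Y$ as an open subset of the special fibre of the relative moduli space. This gives a formal deformation $\mathcal Y'$ of $Y$.

Since $\chi(g\mathcal O_y)=1$, there is a universal object, which we normalize so that its determinant of cohomology is trivial. It extends the kernel of $g$. After twisting by $H$, its determinant of cohomology extends $H$ to $\mathcal Y'$. So $\mathcal Y'$ and the kernel are algebraic, and they give an equivalence $D^b(\mathcal Y')\to D^b(\mathcal Y)$.

On de Rham cohomology this equivalence is horizontal, preserves the line of 2-forms, and is the identity at $t=0$. The local Torelli theorem gives $\mathcal Y'\cong\mathcal Y$ as deformations of $Y$.

Put $\mathcal L_k=\phi^k\mathcal L$ and
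$$\mathcal R=\bigoplus_{k\ge0}\operatorname{Hom}(\mathcal L,\mathcal L_k),\qquad \mathcal S=\bigoplus_{k\ge0}H^0(\mathcal Y,kH).$$
By (P1) and base change, the modules $\mathcal R_k$ are free, and $\operatorname{Hom}^i(\mathcal L,\mathcal L_k)=0$ for $k>0$ and $i\neq0$. Fix a generator of $\omega_{\mathcal Y/\mathfrak o}$. Serre duality gives
$$\operatorname{Ext}^2(\mathcal L,\mathcal L_{-k})=\mathcal R_k^\vee\qquad(k\ge0). \tag{5}$$
By (P3) and Nakayama's lemma, $\mathcal R_1\mathcal R_k=\mathcal R_{k+1}$ for $k\gg0$.

By semicontinuity, (P0)–(P2) hold on the geometric generic fibre. Proposition (4.3) applies there, since $\bar K\cong\mathbf C$. In particular $H$ is ample.

After a finite extension of $\mathfrak o$, we obtain an isomorphism of graded algebras $\mathcal R_K\cong\mathcal S_K$, and compatible isomorphisms
$$\operatorname{Ext}^2(\mathcal L,\mathcal L_{-k})_K\cong H^2(\mathcal Y_K,-kH).$$
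By (BB2), they carry (5) to the usual Serre duality. From now on we regard $\mathcal R$ as a subring of $\mathcal S_K$. In particular, $\mathcal R$ is commutative.

*Step 2: residues.* The scheme $\mathcal Z=\operatorname{Proj}\mathcal R$ is a flat projective model of $\mathcal Y_K$. Its sheaf $\mathcal O(1)$ is an ample line bundle generated by $\mathcal R_1$. The special fibre is a surface, so we can choose $l_1,l_2,l_3\in\mathcal R_1$ with no common zero on $\mathcal Z$.

Let $\mathcal W$ be a regular projective model dominating both $\mathcal Y$ and $\mathcal Z$, and let $\mathcal A$ be the pull-back of $\mathcal O(1)$. Since $\mathcal Y$ is regular, $\omega_{\mathcal W/\mathfrak o}=\mathcal O(\Delta)$ for an effective divisor $\Delta$. This divisor contains every component of the special fibre except the strict transform of $Y$. We claim that
$$H^0(\mathcal W,\mathcal A^k(\Delta))\subset\mathcal R_k\qquad(k\ge0). \tag{6}$$

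Choose $n>k$ and put $s_j=l_j^n$. Since $\mathcal R$ is commutative, the $s_j$ define a Koszul complex
$$\mathcal L_{-k}\to\mathcal L_{n-k}^3\to\mathcal L_{2n-k}^3\to\mathcal L_{3n-k}.$$
There are no negative Ext groups from earlier terms to later ones, so convolutions exist and are unique (**[23]**, §1). Let $C$ be the convolution of the last three terms, placed in degrees $0,1,2$. Let $\epsilon:\mathcal L_{-k}\to C$ be the induced morphism. Over $K$ it is the isomorphism of $\mathcal O(-kH)$ with its Koszul resolution.

Since $n>k$, the module $\operatorname{Hom}^2(\mathcal L,C)$ is a quotient of $\mathcal R_{3n-k}$. So for any $\xi\in\operatorname{Ext}^2(\mathcal L,\mathcal L_{-k})$, the class $\epsilon\xi$ is represented by some $r\in\mathcal R_{3n-k}$. Over $K$, this says that $\xi$ is the Čech class
$$\xi=\pm\Big[\frac r{s_1s_2s_3}\Big]\in H^2(\mathcal Y_K,-kH).$$

Now let $x\in H^0(\mathcal W,\mathcal A^k(\Delta))$. The open sets $\{s_j\ne0\}$ cover $\mathcal W$. So the cocycle $xr/(s_1s_2s_3)$ defines a class in $H^2(\mathcal W,\omega_{\mathcal W/\mathfrak o})$, and its trace lies in $\mathfrak o$. Thus $x$ pairs integrally with every $\xi$. By (5), $x\in\mathcal R_k$. This proves (6).

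*Step 3: comparison of the two rings.* We always have $\mathcal R_k\subset H^0(\mathcal W,\mathcal A^k)$. So (6) gives
$$\mathcal R_k=H^0(\mathcal W,\mathcal A^k)=H^0(\mathcal W,\mathcal A^k(\Delta))\qquad(k\geq 0).$$
Let $\pi:\mathcal W\to\mathcal Z^\nu$ be the map to the normalization of $\mathcal Z$. By ampleness, $\pi_*\mathcal O(\Delta)=\mathcal O$. So $\pi$ contracts every component of $\Delta$.

Hence the special fibre of $\mathcal Z^\nu$ has only one component, and it defines the same valuation as $Y$. A section over $K$ therefore lies in $\mathcal R_k$ exactly when it is regular, as a section of $\mathcal A^k$, at the generic point of $Y$.

Thus $\mathcal R_k=t^{ck}\mathcal S_k$ for some integer $c$. After rescaling the isomorphism $\Psi\phi\Psi^{-1}\cong(-\otimes H)$ over $K$, we have $\mathcal R=\mathcal S$. By (5), also
$$\operatorname{Ext}^2(\mathcal L,\mathcal L_{-k})=H^2(\mathcal Y,-kH).$$

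*Step 4: the Koszul complexes are exact.* Let $\mathcal K_j$ be the convolution of the Koszul complex
$$\mathcal L_j\to\mathcal L_{j+1}^3\to\mathcal L_{j+2}^3\to\mathcal L_{j+3}$$
of $l_1,l_2,l_3$. The spectral sequence computing $\operatorname{Hom}^*(\mathcal L_i,\mathcal K_j)$ has two rows. They are graded pieces of the Koszul complexes of $\mathcal S$ and of its graded dual.

The ring $\mathcal S/t\mathcal S$ is Cohen–Macaulay, because $H^1(Y,kH)=0$ for all $k$. So each row has cohomology at one end only, and this cohomology is free over $\mathfrak o$. There remains a single differential $d_3$.

Compare this with the exact Koszul complex of the line bundles $\mathcal O(kH)$ on $\mathcal Y$. By Step 3, its spectral sequence has the same two free modules, and the two differentials agree over $K$. So they agree over $\mathfrak o$, and $d_3$ is an isomorphism.

Therefore $\operatorname{Hom}^*(\mathcal L_i,\mathcal K_j)=0$ for all $i$. Since $\mathcal K_j$ is built from the $\mathcal L_i$, it is zero.

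*Step 5: the equivalence.* Return to the special fibre, and put $S=\mathcal S/t\mathcal S$. Form the directed dg category on the $L_k$: keep the morphism complexes from $L_i$ to $L_j$ for $i<j$, and the scalars for $i=j$. By (P1) its cohomology lies in degree $0$. By Step 3 it is therefore quasi-equivalent to the category of free graded modules $S(k)$.

We obtain a dg functor from perfect complexes of graded $S$-modules to $D^b(Y)$, with $S(k)\mapsto L_k$. By Step 4 it kills all twists of the Koszul complex of $l_1,l_2,l_3$. The split closure of the quotient by these twists is $D^b(\operatorname{Proj}S)=D^b(Y)$, by the localization theorem **[20]**. So we get an exact endofunctor $F$ of $D^b(Y)$ with $F(\mathcal O(kH))=L_k$.

It is bijective on $\operatorname{Hom}^*(\mathcal O(iH),\mathcal O(jH))$ for $j>i$. For fixed $i$, these $\mathcal O(jH)$ split-generate $D^b(Y)$. So $F$ is bijective on $\operatorname{Hom}^*(\mathcal O(iH),-)$ for every $i$, and hence fully faithful. A fully faithful exact endofunctor of the derived category of a K3 surface is an equivalence (**[14]**, Chapter 7). ∎

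## 6. Mirror symmetry with a group action.

We return to the notation of Sections 1 to 3. The first theorem is HMS2.

**Theorem (6.1).** *For every splitting $N=U\oplus P$ and every chamber $\mathcal C$, there are a K3 surface $Y$ over $\Lambda$ and an equivalence $D\mathcal F(X)\cong D^b(Y)$ with the following properties. The Picard lattice of $Y$ is $P$, its ample cone is $\mathcal C$, and $L_D$ corresponds to $\mathcal O(D)$ for every $D\in P$.*

*Proof.* Start with Theorem (1.1). By Lemma (2.6), $N(Y)=U\oplus P'$, where $P'$ contains $P$ with finite index. Choose $H\in\mathcal C\cap2P$ orthogonal to no root of $P'$.

The vector $f$ is isotropic, and $f\cdot\delta_0=-1$. After replacing $Y$ by a Fourier–Mukai partner and twisting by a line bundle, we may assume that $f=v(\mathcal O_y)$ and $\delta_0=v(\mathcal O)$ (**[14]**, Chapter 10). Then $P'=\operatorname{Pic}Y$. Twists in the sheaves $\mathcal O_C(-1)$ realize the reflections in $(-2)$-curves, so we may also assume that $H$ or $-H$ is ample.

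Take $\phi$ from Proposition (2.5). The transcendental lattice of $Y$ has odd rank, so its only Hodge isometries are $\pm1$ (**[15]**, Chapter 3). Since $\phi$ is a square, it acts trivially there. This gives (P0).

Propositions (2.4), (2.5) and (3.1) give (P1), (P2) and (P3). By Theorem (5.1) we may assume that $H$ is ample and $L_{kH}=\mathcal O(kH)$ for all $k$.

Let $D\in P$. For $k\gg0$, both $kH+D$ and $kH-D$ lie in $\mathcal C$. By Proposition (2.4), the twists by $\mathcal O(kH)$ of $L_D$ and of its derived dual have cohomology only in degree $0$. So $L_D$ and its dual are both sheaves, which means that $L_D$ is locally free. Its Mukai vector shows that $L_D=\mathcal O(D)$.

It remains to prove $P'=P$. For $A\in\mathcal C\cap P$, Proposition (2.4) gives $H^1(Y,kA)=0$ for all $k>0$. If $A\cdot C<0$ for a $(-2)$-curve $C$, then for large $k$ this group would surject onto $H^1(C,kA)\ne0$. So $A$ is nef. Hence the open cone $\mathcal C$ lies in the ample cone, and it meets the hyperplane of no root of $P'$.

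The translates of $\mathcal C$ under the Weyl group of $P$ are dense in the positive cone, and their walls come from roots of $P$. It follows that every root of $P'$ lies in $P$.

Write $P'=U\oplus P''$, where $P''$ contains a root, and let $e_1,e_2$ be the standard basis of this $U$. For each $x\in P''$, some vector $e_1+ae_2+x$ is a root. These vectors and the roots of $P''$ generate $P'$. Therefore $P'=P$, and $\mathcal C$ is the ample cone. ∎

**Lemma (6.2).** *Let $Y$ be a smooth projective variety with an ample line bundle $H$. An autoequivalence which fixes every $\mathcal O(kH)$ up to isomorphism is induced by an automorphism of $Y$.*

*Proof.* Every twist of the image of $\mathcal O_y$ has one-dimensional cohomology, concentrated in degree $0$. So this image is a skyscraper sheaf. The functor is therefore an automorphism followed by tensoring with a line bundle (**[14]**, Corollary 5.23). The line bundle is trivial because $\mathcal O$ is fixed. ∎

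Now let $G$ be a finite group of automorphisms of $X$ which preserves $\omega$ and acts on $\Omega$ by a character $\chi:G\to\{\pm1\}$. Since $G$ preserves $\Omega^{\otimes 2}$, it acts on graded Lagrangians by transporting the function $\alpha_A$. In this way it acts by autoequivalences of $D\mathcal F(X)$.

Put
$$N^\chi=\{v\in N:\ \gamma v=\chi(\gamma)v\ \text{ for all }\gamma\in G\},$$
and let $M$ be its orthogonal complement in $H^2(X,\mathbf Z)$. The deformations of $(X,\kappa,G)$ are $M$-polarized K3 surfaces. The next theorem is HMS3.

**Theorem (6.3).** *Suppose that $M^\perp=U\oplus\check M$. Then there are a K3 surface $Y$ over $\Lambda$, an action of $G$ on $Y$, and an equivalence $D\mathcal F(X)\cong D^b(Y)$ which intertwines the two actions of each $\gamma\in G$. The group $G$ acts on $H^0(Y,\omega_Y)$ by $\chi$, and*
$$\operatorname{Pic}(Y)^G=\check M.$$

*Proof.* Use the given $U$ to split $N=U\oplus P$, so that $\check M\subset P$. No root of $P$ is orthogonal to $\check M$, because such a root would be orthogonal to both $\Omega$ and the Kähler class $\kappa$. So we can choose a chamber $\mathcal C$ which contains a vector $H\in\check M$ with $H^2>2$.

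The set $\mathcal T\cap\check M_{\mathbf C}$ is connected. It contains the period of $X$ and the set $\mathcal U\cap\check M_{\mathbf C}$. Over it, $G$ fixes $\kappa$ and the period lines. By the Torelli theorem, $G$ acts on the family $X_z$ by holomorphic isometries. We choose our paths inside this set and apply Moser's argument equivariantly.

Let $D\in\check M$. Each $\gamma\in G$ sends $\delta_D$ to $\pm\delta_D$. By the uniqueness in Lemma (2.1), it preserves the special Lagrangian sphere of this class at $D+iH$, together with its constant phase. So $L_D$ is represented by a $G$-invariant graded sphere in $(X,\omega)$.

Apply Theorem (6.1). Every $\gamma$ fixes all the objects $L_{kH}=\mathcal O(kH)$. By Lemma (6.2), it acts as an automorphism of $Y$. These automorphisms form an action of $G$, since an automorphism is determined by the functor it induces.

The orientation of a graded Lagrangian is defined by $\Omega$. So $\gamma$ acts on $N(Y)=N$ as $\chi(\gamma)\gamma$, and its invariants in $P$ are $\check M$. Finally, $\gamma$ has degree $\chi(\gamma)$ on the sphere $L_0$. By (F1) it acts by this sign on $H^2(Y,\mathcal O)=\operatorname{Hom}^2(L_0,L_0)$, and hence on $H^0(Y,\omega_Y)$. ∎

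**Remark (6.4).** Since $HH^{<0}(Y)=0$ and $HH^0(Y)=\Lambda$, the coherent $G$-actions on the dg category $D^b(Y)$ with given underlying autoequivalences form a torsor under $H^2(G,\Lambda^*)$ (**[3]**, §3). For cyclic $G$ this group is zero. In that case the equivalence of Theorem (6.3) is coherently equivariant, and the category of equivariant objects is
$$D\mathcal F(X)^G\cong D^b([Y/G]).$$

## 7. Enriques surfaces.

Let $S$ be an Enriques surface with a Kähler form of rational class. Let $p:X\to S$ be its K3 cover, $\iota$ the covering involution, and $\varepsilon$ the non-trivial local system of rank one on $S$.

The form $\Omega^{\otimes2}$ descends to $S$ and defines gradings there. Graded Lagrangians in $S$ need not be orientable. We give them Pin structures relative to the background class $w_2(S)$, so that projective planes are allowed. The background class pulls back to zero on $X$. Otherwise branes are defined as in Section 1. Let $D\mathcal F(S)$ be the resulting split-closed derived category.

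**Theorem (7.1).** *There are an Enriques surface $\check S$ over $\Lambda$ and an $A_\infty$-equivalence*
$$D\mathcal F(S)\cong D^b(\check S).$$
*Every line bundle on $\check S$ corresponds to a brane supported on an embedded Lagrangian $\mathbf{RP}^2$.*

*Proof.* Take $G=\langle\iota\rangle$. Then $M=U(2)\oplus E_8(2)$ and $M^\perp=U\oplus\check M$, with $\check M\cong M$ (**[7]**, Example 9.1). Theorem (6.3) gives a non-symplectic involution $\check\iota$ of $Y$ with invariant lattice $U(2)\oplus E_8(2)$. Such an involution has no fixed points **[21]**. So $\check S=Y/\check\iota$ is an Enriques surface, and by Remark (6.4)
$$D\mathcal F(X)^G\cong D^b(\check S).$$

It remains to identify the left-hand side with $D\mathcal F(S)$. Let $\mathcal B$ be the $A_\infty$-category of the branes $p^{-1}A$, where $A$ is a brane in $S$. We define it using perturbation data pulled back from $S$. These data are regular, since discs in $S$ lift to $X$.

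The involution acts strictly on $\mathcal B$. Sorting the generators into its two eigenspaces gives
$$CF_X(p^{-1}A,p^{-1}B)=CF_S(A,B)\oplus CF_S(A,B\otimes\varepsilon),$$
compatibly with all products. In the crossed product $\mathcal B\rtimes G$, the object $p^{-1}A$ splits into two summands. By this formula, they have the same morphisms as $A$ and $A\otimes\varepsilon$.

So $D\mathcal F(S)$ is the category of perfect modules over $\mathcal B\rtimes G$. This is the category of $G$-equivariant perfect modules over $\mathcal B$ **[8]**.

For $D\in\check M$, the graded sphere $L_D$ is $\iota$-invariant. So it is the preimage of an embedded graded $\mathbf{RP}^2$ in $S$, and it belongs to $\mathcal B$. These spheres include the $\mathcal O(kH)$, which split-generate $D\mathcal F(X)$. Hence $D\mathcal F(S)\cong D\mathcal F(X)^G$.

Finally, the line bundles on $\check S$ are the $\mathcal O(D)$, $D\in\check M$, each with its two linearizations. They correspond to the two branes $A$ and $A\otimes\varepsilon$ supported on $L_D/\iota$. ∎

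**Corollary (7.2).** *The category $D\mathcal F(S)$ is smooth and proper. It is split-generated by finitely many Lagrangian projective planes, and its Serre functor is $(-\otimes\varepsilon)[2]$.*

*Proof.* Finitely many line bundles split-generate $D^b(\check S)$. Under the equivalence, tensoring by $\varepsilon$ becomes tensoring by the sign character of $G$, that is, by the canonical bundle. ∎

**Remark (7.3).** The Picard lattice of the K3 cover of $\check S$ has rank $19$, and its anti-invariant part is $\kappa^\perp\cap M$. So the linear relations satisfied by the Kähler class of $S$ become algebraic classes on the cover of $\check S$. This agrees with the mirror map of **[7]**.

## 8. Other examples.

**Example (8.1).** Let $\iota$ be any non-symplectic involution of $X$ preserving $\omega$. Then $M$ is its invariant lattice, which is determined by Nikulin's invariants $(r,a,\delta)$ **[21]**. The hypothesis $M^\perp=U\oplus\check M$ is the one under which Borcea and Voisin define a mirror involution, with invariants $(20-r,a,\delta)$.

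By Theorem (6.3), $\iota$ acts on $D\mathcal F(X)\cong D^b(Y)$ as an involution $\check\iota$ of exactly this type. Thus
$$D\mathcal F(X)^{\iota}\cong D^b([Y/\check\iota]).$$

**Example (8.2).** Keep the notation of the previous example, and let $E$ be a symplectic two-torus. There is an equivalence $D\mathcal F(E)\cong D^b(\check E)$, where $\check E$ is a Tate curve. The circles of integer slope through the origin correspond to the powers of a line bundle of degree one **[1]**.

The involution $-1$ preserves these branes and reverses their orientations. By Lemma (6.2), it becomes an involution of $\check E$ acting by $-1$ on $H^1(\mathcal O)$, that is, an inversion.

Let $\check W$ be the Borcea–Voisin threefold of $(Y,\check\iota)$ and $\check E$. It is the crepant resolution of $(Y\times\check E)/(\check\iota,-1)$. The derived McKay correspondence **[6]** gives
$$\big(D\mathcal F(X)\otimes D\mathcal F(E)\big)^{(\iota,-1)}\cong D^b(\check W).$$

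If $\iota$ has no fixed points, the quotient $W=(X\times E)/(\iota,-1)$ is smooth, and both $W$ and $\check W$ are Enriques Calabi–Yau threefolds in the sense of **[10]**. To identify the left-hand side with the Fukaya category of $W$, one needs a Künneth theorem for Fukaya categories in dimension three. We do not prove that here.
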